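\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsfonts,amsmath,amssymb}

\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\hh{\mathbb{H}}
\def\ee{\mathcal{E}}
\def\cl{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\tb{\widetilde B}
\def\tg{\widetilde G}
\def\tT{\widetilde T}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\title[Thompson's groups with arbitrary slopes]{Finiteness properties of Thompson's groups with arbitrary slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bieri--Strebel groups of piecewise linear homeomorphisms of a compact interval, a family containing Thompson's group $F$ and its irrational-slope version $F_\tau$. For every choice of slopes and breakpoints and every $n$, we give necessary and sufficient conditions for type $FP_n$ and for type $F_n$. When the slopes are the powers of $\lambda>1$ and the breakpoints lie in $\zz[\lambda^{\pm1}]$, the group is finitely presented exactly when $\lambda$ is a Perron number, and of type $FP_\infty$ exactly when $\lambda$ is an algebraic integer. As consequences, $F(3/2)$ is not finitely presented, and there are uncountably many groups of type $FP_\infty$ without nonabelian free subgroups.
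\end{abstract}

\maketitle

\section*{Introduction}

Let $P$ be a nontrivial multiplicative group of positive reals, $A$ a nonzero $\zz[P]$-submodule of $\rr$, and $I=[0,b]$ with $0<b\in A$. The Bieri--Strebel group $G=G(I;A,P)$ consists of the increasing piecewise linear homeomorphisms of $I$ with slopes in $P$ and finitely many breakpoints, all in $A$. For $\lambda>1$ we write
$$F(\lambda)=G([0,1];\zz[\lambda^{\pm1}],\langle\lambda\rangle).$$
Thus $F(2)$ is Thompson's group $F$, and the golden ratio gives Cleary's group $F_\tau$. Burillo, Nucinkis and Reeves \cite{bnr} used tree diagrams to find a finite presentation of $F_\tau$. Here we decide which of the groups $G$ are finitely presented, and more generally which are of type $F_n$ or $FP_n$.

Type $F_\infty$ is known for $A=\zz[P]$ when $P$ is generated by integers \cite{brown,stein} or by one of certain quadratic units \cite{cleary95,cleary00}. Winstone \cite{winstone} extended the presentation of \cite{bnr} to the case $\lambda^2=r\lambda+s$ with integers $1\le s\le r$, and showed that tree diagrams are not available for $s>r$; see also \cite{molyneux}. Burillo and Felipe \cite{bf} proved that $F(3/2)$ is finitely generated, and left open whether it is finitely presented. In general, Bieri and Strebel \cite{bs} showed that if $G$ is finitely generated, then so are the group $P$ and the module $A$, and the submodule
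$$A_0=\sum_{p\in P}(p-1)A$$
has finite index in $A$. They left the converse open, and the problem of finite generation is still recorded as open in \cite{hsz}. For the analogous groups of discontinuous maps, Tanner \cite{tanner} proved that the commutator subgroup is finitely generated whenever $A\rtimes P$ is.

Our answer is expressed through the metabelian group
$$\Gamma=\{x\mapsto px+a : p\in P,\ a\in A_0\}$$
and its submonoid $\Gamma_{\le1}$ of maps of slope at most $1$. Maps act on the left, and a monoid is of type $FP_m$ if its trivial left module $\zz$ is.

\medskip
{\bf Theorem 5.1} {\it Let $n\ge1$. The group $G$ is of type $FP_n$ if and only if $A/A_0$ is finite, $\Gamma$ is of type $FP_n$, $H_{n+1}(\Gamma;\zz)$ is finitely generated, and $\Gamma_{\le1}$ is of type $FP_{n-1}$.}
\medskip

The case $n=1$ settles finite generation. Finite presentability needs exactly one more condition, so type $F_n$ is characterised as well.

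\medskip
{\bf Theorem 6.1} {\it The group $G$ is finitely presented if and only if it is of type $FP_2$ and the additive semigroup $A_{>0}$ is generated by finitely many $P$-orbits.}
\medskip

For cyclic $P$ these conditions become arithmetic. A \emph{Perron number} is a real algebraic integer $\lambda>1$ whose other conjugates all have modulus less than $\lambda$. For $A=\zz[\lambda^{\pm1}]$ the result reads as follows.

\medskip
{\bf Theorem 7.1} {\it Let $\lambda>1$.
\begin{enumerate}
\item $F(\lambda)$ is finitely generated if and only if $\lambda$ is algebraic and is either an algebraic unit or not conjugate to $\lambda^{-1}$.
\item $F(\lambda)$ is of type $FP_2$ if and only if $\lambda$ is an algebraic integer. It is then of type $FP_\infty$.
\item $F(\lambda)$ is finitely presented if and only if $\lambda$ is a Perron number. It is then of type $F_\infty$.
\end{enumerate}}

So the groups with $\lambda^2=r\lambda+s$ are of type $F_\infty$ for all $r,s\ge1$, whereas $F(3/2)$ is not of type $FP_2$. The group $F((7+\sqrt{33})/4)$ satisfies the conditions of Bieri and Strebel without being finitely generated. The group $F(\sqrt2)$ is of type $FP_\infty$ but is not finitely presented. Groups with these two properties were first found by Bestvina and Brady \cite{bb}, and uncountable families were built in \cite{leary,brownleary}. We know of no earlier examples without free subgroups.

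\medskip
{\bf Corollary 7.2} {\it There are uncountably many pairwise nonisomorphic groups of type $FP_\infty$ which contain no nonabelian free subgroup.}
\medskip

After the preliminaries, Section 2 deals with finite generation. Sections 3 and 4 compare piecewise linear maps with affine maps homologically, and the three theorems are proved in Sections 5--7. The idea that the affine group governs the homology of piecewise linear groups goes back to \cite{bs,greenberg}. The reader is assumed to know the standard facts on finiteness properties, for which see \cite{brown}. In particular, $FP_1$ means finitely generated, and for $n\ge2$, type $F_n$ means finitely presented and of type $FP_n$.

\section{Definitions and first properties}

Both $A$ and $A_0$ are dense in $\rr$, and $\Gamma$ preserves every coset of $A_0$ in $A$. We write $T_a$ for translation by $a$, and $p_a$ for the homothety $x\mapsto a+p(x-a)$. For $a\in A$ the maps $p_a$ form the stabiliser $\Gamma_a\cong P$, and these stabilisers generate $\Gamma$.

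An \emph{interval} is a set $[x,y]$ with $x\le y$ in $A$. It is \emph{proper} if $x<y$. A \emph{PL map} is a continuous map which, on each compact part of its domain, consists of finitely many restrictions of elements of $\Gamma$, with breaks in $A$. Let $G(J)$ be the group of PL homeomorphisms of a proper interval $J$. Consecutive pieces of an element of $G$ differ by a homothety $p_a$, so $G=G(I)$.

By \cite[Theorem A4.1]{bs}, there is a PL homeomorphism between two proper intervals whenever their corresponding endpoints are congruent modulo $A_0$. Hence every PL map from an interval to $\rr$ extends to an element of the group $B$ of compactly supported PL homeomorphisms of $\rr$.

Two further facts will be used without comment. First, $G(J)$ contains \emph{bumps}, that is, elements with no interior fixed point. To obtain one, use slope $p\ne1$ near the left end, slope $p^{-1}$ near the right end, and a translation in between. Second, if $J\cap J'$ is proper, then $G(J)$ and $G(J')$ generate $G(J\cup J')$. Indeed, after multiplication by an element of one of these two groups, any given element fixes a chosen point of $A$ inside $J\cap J'$.

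\begin{lem}[\cite{bs}]\label{nec}
If $G$ is finitely generated, then $P$ is finitely generated and $A/A_0$ is finite.
\end{lem}

\begin{proof}
The slope at $0$ maps $G$ onto $P$. The breaks of the elements of a finitely generated subgroup lie in finitely many cosets of $A_0$, while each point of $A\cap(0,b)$ is a break of some element of $G$.
\end{proof}

\begin{lem}\label{hnn}
Let $J\subset(0,b)$ be a proper interval. Then $G$ has a normal subgroup $G^\sharp$ which is an ascending HNN extension of $G(J)$, and such that $G/G^\sharp$ is a quotient of a subgroup of $P\times P$. Consequently, if one of the groups $G(J)$ is of type $FP_n$, where $n\ge1$, then they all are.
\end{lem}

\begin{proof}
Take $m\in A$ inside $J$, and $t\in G$ moving all points of $(0,m)$ to the left and all points of $(m,b)$ to the right. The intervals $t^kJ$ exhaust $(0,b)$. So $G^\sharp=\langle G(J),t\rangle$ is an ascending HNN extension, and it contains the kernel of the map $G\to P\times P$ given by the slopes at the ends. For the last claim, use Lemma \ref{nec} and note that $A\rtimes P$ can move any interval inside any proper interval.
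\end{proof}

It is convenient to let $G$ act on the line. Choose a bump $T\in G$ moving points to the right, a point $x\in A_0\cap(0,b)$, a positive $c\in A_0$, and a PL homeomorphism $[x,Tx]\to[0,c]$. This extends to a PL homeomorphism $(0,b)\to\rr$ conjugating $T$ to $T_c$. \emph{In Sections 2--6 we use this coordinate unless stated otherwise.} Thus $G$ acts on $\rr$ by PL maps, it contains $B$ and $T=T_c$, and $G/B\le P\times P$. For $a\in A$, the subgroups $G_{\le a}$ and $G_{\ge a}$ of elements supported on one side of $a$ are isomorphic to groups $G(J)$.

We also need the group $\widehat G$ of PL homeomorphisms of $\rr$ with finitely many breaks. Let $\delta(a,p)$ be the identity to the left of $a$ and $p_a$ to the right. Since the homotheties generate $\Gamma$, the germs at $\pm\infty$ give an exact sequence
\begin{equation}\label{ghat}
1\to B\to\widehat G\to\Gamma\times\Gamma\to1.
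\end{equation}
The next presentation is essentially due to Brin and Squier \cite{brinsquier}.

\begin{lem}\label{bsq}
The group $\widehat G$ is generated by $\Gamma$ and the $\delta(a,p)$, subject to the relations of $\Gamma$ and
\begin{gather*}
\delta(a,p)\delta(a,q)=\delta(a,pq),\qquad \gamma\delta(a,p)\gamma^{-1}=\delta(\gamma a,p),\\
\delta(a,p)\delta(a',q)\delta(a,p)^{-1}=\delta(p_aa',q)\quad\text{for }a<a'.
\end{gather*}
\end{lem}

\begin{proof}
These relations let us move to the left first the letters from $\Gamma$, then the letters with the smallest break, and so on. The result is a word $\gamma\delta(a_1,q_1)\cdots\delta(a_k,q_k)$ with $a_1<\dots<a_k$ and all $q_i\ne1$. Each element of $\widehat G$ has exactly one such expression, as one sees by reading its pieces from left to right.
\end{proof}

\section{Finite generation}

\begin{lem}\label{commut}
If $A/A_0$ is finite and $\Gamma$ is finitely generated, then the commutator subgroup $B'$ lies in a finitely generated subgroup of $G$.
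\end{lem}

\begin{proof}
Generate $\Gamma$ by finitely many translations and homotheties $p_0$ with $p>1$, including $T_{pc}$ for each of these $p$. Let $H$ be generated by $T$ and the following elements of $B$:
\begin{itemize}
\item for each generator of $\Gamma$, an element agreeing with it on $[-c,2c]$;
\item for each of these $p$ and each $z$ in a transversal for $A/A_0$, an element with the same germ at $z$ as $\delta(z,p)$;
\item finitely many bumps on intervals of length less than $c$ whose interiors cover $[0,c]$.
\end{itemize}

We first show that every germ of an element of $G$ is a germ of an element of $H$; compare the compact generation in \cite{tanner}. The elements of $\Gamma$ all of whose germs come from $H$ form a subgroup. It contains the generating translations, since these commute with $T$. It then contains the generators $p_0$, since $p_0=T_{pc}^k\,p_0\,T^{-k}$ for all $k$. So it is $\Gamma$. A germ at a break has the form $\gamma'\delta(z,p)\gamma$, and so it also comes from $H$.

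Next, given $x\in\rr$ and $\varepsilon>0$, some element of $H$ supported in $(x-\varepsilon,x+\varepsilon)$ moves $x$. Indeed, a power of $T$ brings $x$ into $[0,c]$, and if $\varepsilon<c$ a generator then multiplies the radius by some fixed $p>1$. Repeating this, we reach the case $x\in[0,c]$ and $\varepsilon\ge c$, where one of the bumps will do.

Now we show that $H\cap B$ is normal in $G$. Given $g\in G$, cover $\rr$ by bounded open intervals on each of which $g$ agrees with an element of $H$. Let $H_g$ be generated by the elements of $H$ supported in members of this cover, so that $gH_gg^{-1}\le H\cap B$. Let $f\in H\cap B$ be supported in $[x,y]$, and consider the orbit of $y$ under the elements of $H_g$ supported in $[x,\infty)$. Its infimum is fixed by all these elements, so it equals $x$ by the previous paragraph. Thus $H_g$ conjugates $f$ into a member of the cover, and $f\in H_g$. This proves normality.

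We finish with Higman's commutator trick \cite{higman}. Given $f_1,f_2\in B$, a suitable conjugate $h$ of a bump in $H$ moves the union of their supports off itself. Then $[f_1,f_2]=[[f_1,h],f_2]$ lies in $H\cap B$.
\end{proof}

\begin{prop}\label{fg}
If $A/A_0$ is finite, and $\Gamma$ and $H_2(\Gamma;\zz)$ are finitely generated, then $G$ is finitely generated.
\end{prop}

\begin{proof}
By Lemma \ref{commut} it suffices to show that $B/B'$ is finitely generated. As in \cite{bs}, we use a five-term exact sequence. An element of $\widehat G$ agrees on any interval with an element of $B$, so $[\widehat G,B]=B'$. Hence \eqref{ghat} gives an exact sequence
$$H_2(\Gamma\times\Gamma;\zz)\to B/B'\to H_1(\widehat G;\zz).$$
The first group is finitely generated by the K\"unneth formula, and the last one by Lemma \ref{bsq}.
\end{proof}

\section{Categories of intervals}

\emph{From here to the end of Section 6 we assume that $P$ is finitely generated and that $A/A_0$ is finite.} By Lemma \ref{nec}, this holds on both sides of each equivalence to be proved.

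Left and right modules over a small category $\mathcal D$ are, respectively, covariant and contravariant functors to abelian groups. Free modules are direct sums of representable ones. We put $H_*(M)=\operatorname{Tor}^{\mathcal D}_*(M,\zz)$, and say that $\mathcal D$ is of type $FP_m$ if the constant left module $\zz$ is.

Let $X_*$ be a free resolution of a left module $X$, and $(M_i)$ a family of right modules. The natural map $(\prod M_i)\otimes X_*\to\prod(M_i\otimes X_*)$ is injective. We denote the homology of its cokernel by $\Delta^{\mathcal D}_*(M_i;X)$. There are long exact sequences in both variables, as well as
\begin{equation}\label{les}
\cdots\to\operatorname{Tor}_j\Big(\prod M_i,X\Big)\to\prod\operatorname{Tor}_j(M_i,X)\to\Delta_j^{\mathcal D}(M_i;X)\to\cdots.
\end{equation}
The Bieri--Eckmann criterion \cite{be} says that $X$ is of type $FP_m$ if and only if $\Delta_j^{\mathcal D}(M_i;X)=0$ for all $j\le m$ and all families, and that it suffices to test families of representable modules. The proof for categories is the same as for rings; see also \cite{mpn}. We omit $X$ when $X=\zz$. A single module in place of a family stands for a constant family with arbitrary index set.

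Let $\ee$ be the category of intervals and PL maps between them, not necessarily onto. Let $\ee_0$ be the subcategory of \emph{affine} maps, meaning restrictions of elements of $\Gamma$. Let $C_k(J)$ be the free abelian group on the tuples $x_0<\dots<x_k$ in $A\cap J$. With the simplicial boundary, $C_*$ is a resolution of $\zz$ by left $\ee$-modules. Over $\ee_0$ it is a free resolution, with one generator for each $\Gamma$-orbit of tuples. The module $C_0$ is finitely generated and free over both categories.

Let $U$ be an interval, a closed half-line with endpoint in $A$, or $\rr$. Let $M_U(J)$ and $N_U(J)$ be the free abelian groups on the affine maps $J\to U$ and on the PL maps $J\to U$, respectively. Then $M_U$ is a direct limit of representable $\ee_0$-modules, so it is flat with $H_0(M_U)=\zz$. The same holds for $N_U$ over $\ee$.

The main construction is a short resolution of $N_U$ over $\ee_0$. A \emph{jump function} is a finitely supported function $\mu$ from the points of $A$ in the interior of $U$ to $P$. Choose a PL map $f_\mu\colon U\to\rr$ whose slope is multiplied by $\mu(a)$ on crossing $a$. For $Y\subset U$, let $M_{\mu,Y}(J)$ be free on the maps $e\colon J\to Y$ for which $f_\mu e$ is affine. Thus $M_{\mu,Y}\cong M_{f_\mu Y}$.

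For $\mu\ne1$, let $l=l(\mu)$ and $r=r(\mu)$ be the least and the greatest point of its support. Let $\mu^l$ and $\mu^r$ be obtained by deleting the jump at $l$ and at $r$, respectively. Put
\begin{gather*}
K_0=\bigoplus_\mu M_{\mu,U},\qquad K_2=\bigoplus_{\mu\ne1}M_{\mu,[l,r]},\\
K_1=\bigoplus_{\mu\ne1}\big(M_{\mu,U\cap[l,\infty)}\oplus M_{\mu,U\cap(-\infty,r]}\big).
\end{gather*}
Denote the basis elements by $e[\mu]$ in $K_0$, by $e[\mu,l]$ and $e[\mu,r]$ in $K_1$, and by $e[\mu,lr]$ in $K_2$. With the convention $e[1,l]=e[1,r]=0$, define
\begin{gather*}
\partial e[\mu]=e,\qquad \partial e[\mu,l]=e[\mu]-e[\mu^l],\qquad\partial e[\mu,r]=e[\mu]-e[\mu^r],\\
\partial e[\mu,lr]=e[\mu,l]-e[\mu^r,l]-e[\mu,r]+e[\mu^l,r].
\end{gather*}
These formulas make sense because only the jumps in the interior of $eJ$ affect whether $f_\mu e$ is affine. Substitution gives $\partial^2=0$.

\begin{prop}\label{res}
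The sequence $0\to K_2\to K_1\to K_0\to N_U\to0$ is exact.
\end{prop}

\begin{proof}
Filter the $K_i$ by the number of jumps of $\mu$, and $N_U$ by the number of breaks of $e$. The associated graded complex is a direct sum over $\mu$. For $\mu=1$ the summand is the identity map of $M_U$. For $\mu\ne1$ it is
$$0\to M_{\mu,[l,r]}\to M_{\mu,U\cap[l,\infty)}\oplus M_{\mu,U\cap(-\infty,r]}\to M_{\mu,U}\to Q_\mu\to0,$$
where $Q_\mu(J)$ is free on those basis elements of $M_{\mu,U}(J)$ whose image contains $[l,r]$ in its interior. This is exact.
\end{proof}

\begin{cor}\label{same}
For right $\ee$-modules, $H_*$ and $\Delta_*$ are the same over $\ee$ and over $\ee_0$.
\end{cor}

\begin{proof}
The $K_i$ are flat, so the homology of $N_U$ over $\ee_0$ is that of the complex $H_0(K_*)$. Its graded pieces are $\zz$ for $\mu=1$, and the acyclic complex $\zz\to\zz^2\to\zz$ otherwise. So $N_U\otimes_{\ee_0}C_*$ is a resolution of $\zz$ for every interval $U$. This says that inducing $C_*$ from $\ee_0$ to $\ee$ gives a free resolution of $\zz$.
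\end{proof}

From now on $\Delta$ without a superscript refers to $\ee_0$.

\section{Comparison with the affine group}

We now study the modules $M_U$ for lines, half-lines and intervals, in this order. A right $\Gamma$-module $V$ defines a right $\ee_0$-module $\underline V$, whose value is $V$ on proper intervals and the coinvariants $V_{\Gamma_x}$ on a point $x$. For instance, $M_\rr=\underline{\zz\Gamma}$.

\begin{lem}\label{line}
There is a natural isomorphism $\Delta_*(\underline{V_i})\cong\Delta^\Gamma_*(V_i)$.
\end{lem}

\begin{proof}
We have $\underline V\otimes_{\ee_0}C_*=V\otimes_\Gamma C_*(\rr)$. The cokernel complex defining $\Delta$ vanishes in degree $0$. In positive degrees, $C_*(\rr)$ is a free $\Gamma$-resolution of $X=\ker(\zz[A]\to\zz)$, shifted by one. So $\Delta_j(\underline{V_i})=\Delta^\Gamma_{j-1}(V_i;X)$. The module $\zz[A]$ is a finite sum of modules $\zz[\Gamma/\Gamma_x]$, and hence of type $FP_\infty$. Therefore $\Delta^\Gamma_{j-1}(V_i;X)\cong\Delta_j^\Gamma(V_i;\zz)$.
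\end{proof}

For the other two cases we avoid taking coinvariants at points. A \emph{system} is a right module $W$ over the category of intervals in which a morphism $J\to J'$ is an element $\gamma\in\Gamma$ with $\gamma J\subset J'$. It determines an $\ee_0$-module $\overline W$ by taking $\Gamma_x$-coinvariants at each point $x$. It also determines a complex of right $\Gamma$-modules and its hyperhomology,
$$E_k(W)=\bigoplus_{x_0<\dots<x_k}W([x_0,x_k]),\qquad \hh_*(W)=H_*(\Gamma;E_*(W)).$$
Let $W_U(J)$ be free on the $\gamma\in\Gamma$ with $\gamma J\subset U$, so that $\overline{W_U}=M_U$.

Suppose that $W=\prod W_i$, where each $W_i$ is a direct sum of systems $W_U$ or $W_U/W_{U'}$. Each $W_i(x)$ is free over the finitely generated abelian group $\Gamma_x$, and $\Gamma$ acts freely on tuples with $k\ge1$. So the modules $E_k(W)$ are $\Gamma$-acyclic, and
$$\hh_*(W)=H_*\Big(\prod\overline{W_i}\Big).$$
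Let $W_i^{\le t}$ be spanned by the $\gamma$ of slope at most $t$. The \emph{bounded part} of $W$ is the subsystem $W^b=\bigcup_t\prod_iW_i^{\le t}$.

We use twice an observation familiar from Novikov homology. If $V$ is a module over an abelian group, and $1-h$ is bijective on $V$ for some element $h$ of the group, then all homology with coefficients in $V$ vanishes. This is because $h$ acts trivially on the homology.

\begin{lem}\label{half}
Suppose that each $W_i$ is a direct sum of systems $W_\rr/W_U$ with $U$ a half-line, and let $W=\prod W_i$. Then $\hh_*(W)=\hh_*(W^b)=0$ and $\Delta_*(\overline{W_i})=0$.
\end{lem}

\begin{proof}
Treating the two directions separately, assume that all the half-lines are bounded above. Then $W([x,y])=W(y)$ depends only on $y$. The complex $E_*(W)$ is the standard complex computing the derived direct limits of $W(y)$ as $y\to-\infty$. Its homology is therefore $V=\varinjlim W(y)$, in degree $0$.

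Fix a negative $a\in A_0$. The action of $T_a$ on $V$ is induced by the endomorphisms $\gamma\mapsto\gamma T_a$ of the groups $W_i(y)$. These are locally nilpotent, because $\gamma(y+ka)\to-\infty$. So $1-T_a$ is bijective on each $W_i(y)$, hence on $W(y)$ and on $V$. Thus $H_*(A_0;V)=0$, and so $\hh_*(W)=H_*(\Gamma;V)=0$.

Since $T_a$ preserves slopes, the same proof applies to $W^b$. Applying the result also to each single $W_i$, we get the last claim from \eqref{les}.
\end{proof}

\begin{lem}\label{interval}
The category $\ee_0$ is of type $FP_m$ if and only if the monoid $\Gamma_{\le1}$ is.
\end{lem}

\begin{proof}
Consider a family of representable modules $M_{J_i}$. Those with $J_i$ a point vanish on proper intervals and contribute nothing to $\Delta$. So assume that all $J_i=[x_i,y_i]$ are proper. After applying elements of $\Gamma$, their lengths lie between $1$ and a fixed constant. Put $W=\prod W_{J_i}$.

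The system $W/W^b$ vanishes on proper intervals. Its value at a point $x$ is
$$\varinjlim_t\prod_i W_{J_i}(x)/W_{J_i}^{\le t}(x).$$
An element $h\in\Gamma_x$ of slope less than $1$ acts locally nilpotently on each factor, so $1-h$ is bijective on this module. By Shapiro's lemma $\hh_*(W/W^b)=0$, and thus $\hh_*(W)=\hh_*(W^b)$.

Next consider the exact sequences
$$0\to W_{J_i}\to W_{[x_i,\infty)}\oplus W_{(-\infty,y_i]}\to W_\rr\to Q_i\to0,$$
where $Q_i(J)$ is free on the $\gamma$ for which $J_i$ lies in the interior of $\gamma J$. They are graded by slope, so they stay exact on passing to the bounded parts of the products.

We claim that $E_*(\prod Q_i^{\le t})$ is acyclic for each $t$. This complex is the tensor product of $\prod Q_i^{\le t}$ with $C_*$ over the poset of intervals, and $C_*$ is a free resolution of $\zz$ over this poset. The tuples of diameter at most $1/t$ span another free resolution. To see this, enlarge any finite subset of $A\cap J$ until its gaps are at most $1/t$. The complex of such tuples on the enlarged set collapses to a point, by repeatedly removing the leftmost vertex. Now $Q_i^{\le t}$ vanishes on intervals of length at most $1/t$, so the tensor product with this second resolution is zero. This proves the claim.

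By the claim and Lemma \ref{half}, inclusion induces an isomorphism
$$\hh_*(W^b)\cong\hh_*\Big(\big(\prod W_\rr\big)^b\Big)=H_*\Big(\Gamma;\big(\prod\zz\Gamma\big)^b\Big).$$
Let $\Lambda=\zz[\Gamma_{\le1}]$. With $h$ as above, $\zz\Gamma=\bigcup_k\Lambda h^{-k}$ is a flat left $\Lambda$-module, and $(\prod\zz\Gamma)^b=(\prod\Lambda)\otimes_\Lambda\zz\Gamma$. We conclude that
$$H_*\Big(\prod M_{J_i}\Big)\cong\operatorname{Tor}_*^\Lambda\Big(\prod\Lambda,\zz\Big),$$
compatibly with the maps to $\prod\zz$ in degree $0$. The Bieri--Eckmann criterion finishes the proof.
\end{proof}

\section{Homological finiteness}

\begin{thm}\label{fpn}
Let $n\ge1$. The group $G$ is of type $FP_n$ if and only if
\begin{enumerate}
\item $A/A_0$ is finite,
\item $\Gamma$ is of type $FP_n$,
\item $H_{n+1}(\Gamma;\zz)$ is finitely generated, and
\item $\Gamma_{\le1}$ is of type $FP_{n-1}$.
\end{enumerate}
\end{thm}

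Condition (4) is empty for $n=1$. In general it says that minus the logarithm of the slope represents a point of the Bieri--Renz invariant $\Sigma^{n-1}(\Gamma;\zz)$ of \cite{br}.

We begin with two observations. Since $\prod\zz$ is torsion-free, we have $H_j(\Gamma;\prod\zz)=H_j(\Gamma;\zz)\otimes\prod\zz$. For an abelian group $H$, the map $H\otimes\prod\zz\to\prod H$ is onto for all index sets exactly when $H$ is finitely generated, and it is then bijective. So, by \eqref{les},
\begin{equation}\label{three}
\text{if $\Gamma$ is of type $FP_n$, then condition (3) holds}\iff\Delta^\Gamma_{n+1}(\zz)=0.
\end{equation}

Next, for a tuple $\sigma=(x_0<\dots<x_k)$ put $J_\sigma=[x_0,x_k]$ and $G_\sigma=\prod_iG([x_{i-1},x_i])$. For each $k$ there are finitely many $B$-orbits of tuples. Summing over representatives, we have
\begin{equation}\label{ck}
C_k=\bigoplus_\sigma\zz\ee(J_\sigma,-)\otimes_{G_\sigma}\zz
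\end{equation}
as $\ee$-modules. The group $G_\sigma$ acts freely on $\ee(J_\sigma,J)$, so free resolutions of $\zz$ over the groups $G_\sigma$ induce a free resolution of $C_k$.

\begin{proof}[Proof of necessity]
Let $G$ be of type $FP_n$. By Lemma \ref{hnn} and \eqref{ck}, each $C_k$ is of type $FP_n$ over $\ee$, and $C_0$ is finitely generated and free. Hence $\ee$ is of type $FP_{n+1}$. By Corollary \ref{same}, $\Delta_j$ vanishes for $j\le n+1$ on all families of $\ee$-modules.

For $x\le y$ in $A$, let $\widetilde Q(J)$ be free on the germs along $[x,y]$ of those $f\in B$ which map $[x,y]$ into the interior of $J$. This is a right $\ee$-module. A map $e\colon J'\to J$ sends $f$ to $e^{-1}f$ if $f[x,y]$ lies in the interior of $eJ'$, and to $0$ otherwise. Over $\ee_0$ the affine germs span a direct summand $Q$. Identifying an affine germ with its inverse, we obtain an exact sequence
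$$0\to M_{[x,\infty)}/M_{[x,y]}\to M_\rr/M_{(-\infty,y]}\to Q\to0.$$
By Lemma \ref{half}, it follows that
$$\Delta_j(M_{[x_i,\infty)}/M_{[x_i,y_i]})=0\quad\text{for }j\le n$$
and any family of pairs $x_i\le y_i$.

Take first $x_i=y_i$. Points contribute nothing to $\Delta$, so $\Delta_j(M_{[x_i,\infty)})=0$ for $j\le n$. Lemmas \ref{half} and \ref{line} then give condition (2). For general pairs we now get $\Delta_j(M_{[x_i,y_i]})=0$ for $j\le n-1$, and Lemma \ref{interval} gives condition (4). Finally, $\underline\zz$ is an $\ee$-module, so condition (3) follows from Lemma \ref{line} and \eqref{three}.
\end{proof}

Sufficiency rests on two lemmas about the module $N=N_\rr$.

\begin{lem}\label{vanish}
The four conditions of Theorem \ref{fpn} imply that $\Delta_{n+1}(N)=0$.
\end{lem}

\begin{proof}
Use Proposition \ref{res} with $U=\rr$. We have $\Delta_{n-1}(K_2)=0$ by Lemma \ref{interval}, and $\Delta_n(K_1)=0$ by Lemmas \ref{half} and \ref{line}. So $\Delta_{n+1}(K_0)\to\Delta_{n+1}(N)$ is onto. It remains to prove that $\Delta_{n+1}(K_1)\to\Delta_{n+1}(K_0)$ is onto.

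Since $\widehat G=\bigsqcup_\mu f_\mu^{-1}\Gamma$, we have $K_0=\underline{V_0}$ with $V_0=\zz\widehat G$. Replacing each half-line by the whole line embeds $K_1$ in $\underline{V_1}$, where $V_1$ is a free $\Gamma$-module with two generators for each $\mu\ne1$. By Lemma \ref{half}, this embedding induces an isomorphism on $\Delta_*$.

The map $\partial$ extends to a map $V_1\to V_0$. It sends the two generators belonging to $\mu$ to $g-g'$ and $g-g''$, where $g=f_\mu^{-1}$. Here $g'$ is obtained by removing the leftmost break of $g$ and keeping the germ at $+\infty$, and $g''$ by removing the rightmost break and keeping the germ at $-\infty$. So in the cokernel each element of $\widehat G$ is identified with both of its germs at infinity. By \eqref{ghat}, the cokernel is $\zz$.

As $\Delta^\Gamma_n$ vanishes, $\Delta_{n+1}^\Gamma$ is right exact. So the cokernel of $\Delta^\Gamma_{n+1}(V_1)\to\Delta^\Gamma_{n+1}(V_0)$ is $\Delta^\Gamma_{n+1}(\zz)$, which is zero by \eqref{three}. Now apply Lemma \ref{line}.
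\end{proof}

\begin{lem}\label{step}
Let $n\ge2$. If $G$ is of type $FP_{n-1}$ and $\Delta_{n+1}(N)=0$, then $G$ is of type $FP_n$.
\end{lem}

\begin{proof}
Fix an index set, and put $\Pi=\prod\zz G$ and $M=\prod N$. Since $N$ is flat over $\ee$, the hypothesis says that $H_n(M)=0$. We must show that $H_{n-1}(G;\Pi)=0$.

By \eqref{ck} there is a spectral sequence
$$E^1_{k,q}=\bigoplus_\sigma H_q(G_\sigma;M(J_\sigma))\ \Longrightarrow\ H_{k+q}(M).$$
Each $G_\sigma$ is of type $FP_{n-1}$, and $M(J_\sigma)$ is a product of free $G_\sigma$-modules. So the rows $0<q<n-1$ vanish, and the row $q=0$ is $\prod C_*(\rr)$, which is exact in positive degrees. Also $E^1_{0,n-1}=0$. Therefore $H_n(M)=0$ forces $d^1\colon E^1_{2,n-1}\to E^1_{1,n-1}$ to be onto.

Let $J=[x,y]$ be proper. Its pointwise stabiliser $G^J=G_{\le x}\times G_{\ge y}$ has finitely many generators $g_1,\dots,g_m$, and $N(J)=\zz[G/G^J]$. Right multiplication by the $g_i-1$ gives an exact sequence $\Pi^m\to\Pi\to M(J)\to0$. It is a product of exact sequences of free $G(J)$-modules, so it splits and stays exact under $H_{n-1}(G(J);-)$. The $g_i$ centralise $G(J)$ and act trivially on $H_*(G;\Pi)$. Hence the map induced by the inclusion $G(J)\le G$ factors as
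$$H_{n-1}(G(J);\Pi)\twoheadrightarrow H_{n-1}(G(J);M(J))\xrightarrow{\ \theta\ }H_{n-1}(G;\Pi).$$
These maps $\theta$ are compatible with moving $J$ by elements of $B$, and together they define a map $\theta$ on $E^1_{1,n-1}$.

We claim that $\theta d^1=0$. Let $\sigma=(x<y<z)$ and write $G_\sigma=G_-\times G_+$. The homology of $G_-$ with coefficients in $M(J_\sigma)$ vanishes in degrees strictly between $0$ and $n-1$, so there is an exact sequence
$$H_{n-1}(G_-;M(J_\sigma))\to H_{n-1}(G_\sigma;M(J_\sigma))\to H_{n-1}(G_+;M(J_\sigma)_{G_-}).$$
The coefficient modules on the left and on the right are split quotients of $\Pi$, over $G_-$ and $G_+$ respectively. So the middle group is generated by the images of $H_{n-1}(G_\pm;\Pi)$. Take a class coming from $H_{n-1}(G_-;\Pi)$. The face $(y,z)$ kills it, because $G_-$ maps trivially to $G_+$. The faces $(x,z)$ and $(x,y)$ have opposite signs, and $\theta$ takes the same value on both images. The case of $G_+$ is symmetric, and the claim follows.

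As $d^1$ is onto, $\theta=0$. So $H_{n-1}(G(J);\Pi)\to H_{n-1}(G;\Pi)$ is zero. We finish by showing that this map is onto, using the group $G^\sharp$ of Lemma \ref{hnn}.

In the Mayer--Vietoris sequence of the HNN extension, the endomorphism of $H_{n-2}(G(J);\Pi)$ is the product of the corresponding endomorphisms of $H_{n-2}(G(J);\zz G)$. These are injective, since $H_{n-1}(G^\sharp;\zz G)=0$. So $H_{n-1}(G(J);\Pi)$ maps onto $H_{n-1}(G^\sharp;\Pi)$. Next, $G^\sharp$ is of type $FP_{n-1}$, so $H_q(G^\sharp;\Pi)$ vanishes for $0<q<n-1$ and equals $\prod\zz[G/G^\sharp]$ for $q=0$. The latter module is acyclic for the finitely generated abelian group $G/G^\sharp$. By the Lyndon--Hochschild--Serre spectral sequence, $H_{n-1}(G^\sharp;\Pi)$ maps onto $H_{n-1}(G;\Pi)$.
\end{proof}

\begin{proof}[Proof of sufficiency]
The case $n=1$ is Proposition \ref{fg}. The conditions for $n$ imply those for $n-1$, so Lemmas \ref{vanish} and \ref{step} provide the inductive step.
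\end{proof}

\section{Finite presentation}

\begin{thm}\label{fp}
The group $G$ is finitely presented if and only if it is of type $FP_2$ and the additive semigroup $A_{>0}$ is generated by finitely many $P$-orbits.
\end{thm}

\begin{proof}[Proof of necessity]
Here we use the original coordinate on $[0,b]$. Let $S$ range over the subsemigroups of $A_{>0}$ generated by finitely many $P$-orbits. An \emph{$S$-cut} is a set $U\subset A$ with $0\in U$, $b\notin U$ and $U-S\subset U$. It is \emph{genuine} if $U-A_{>0}\subset U$.

Suppose that $g\in G$ is affine on the pieces of a subdivision $0=x_0<\dots<x_k=b$ whose lengths lie in $S$. For an $S$-cut $U$, exactly one $i$ has $x_{i-1}\in U$ and $x_i\notin U$. Let $\kappa(g,U)\in\Gamma$ be the map agreeing with $g$ on $[x_{i-1},x_i]$. Then $gU=\kappa(g,U)U$ is again an $S$-cut. Refining the subdivision, with lengths still in $S$, does not change $\kappa(g,U)$.

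Fix a finite presentation with a symmetric generating set, and a subdivision for each generator. For each relator, pull back the subdivisions of its letters to a common one. If $S$ contains all the resulting lengths, the relators are respected. So $G$ acts on the $S$-cuts, and $\kappa$ extends from the generators to a cocycle:
$$\kappa(gh,U)=\kappa(g,hU)\kappa(h,U).$$
For finitely many given elements with given subdivisions, this cocycle obeys the rule above once $S$ is large enough. On genuine cuts it obeys the rule for all elements and subdivisions.

Let $Z\subset A\cap[0,b]$ be a finite set containing the subdivision points of the generators, an interior point of each coset of $A_0$, and two interior points $z_0<z_1$. For each interior $z\in Z$, choose a finite generating set of $G([0,z])$ containing a bump, with subdivisions having $z$ as a vertex. Take $S$ large enough for all these elements, and with $z_0\in S$. For an $S$-cut $U$ define the genuine cut
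$$U^*=A_{\le0}\cup\{a\in A\cap(0,b):\kappa(h,U)=1\text{ for all }h\in G([0,a])\}.$$
If $z\in U$, then $\kappa(h,U)=1$ for the generators of $G([0,z])$, and hence for all its elements. If $z\notin U$, this fails for the bump. So $U^*\cap Z=U\cap Z$.

Since $gG([0,a])g^{-1}=G([0,ga])$, the cocycle identity gives $(gU)^*=g(U^*)$. We have $\kappa(g,U)=\kappa(g,U^*)$ for the generators, and hence by induction for all $g$. Consequently, whenever $\gamma=\kappa(g,U^*)$, the sets $\gamma U$ and $\gamma U^*$ agree on $Z$.

Now take $U=z_0-(S\cup\{0\})$. Then $x=\sup U^*$ lies in $[z_0,z_1]$. Given $a\in A$, choose $\gamma\in\Gamma$ taking $a$ to an interior point of $Z$, with slope so small that $\gamma x\in(0,b)$. Some $g\in G$ agrees with $\gamma$ near $x$, and then $\gamma=\kappa(g,U^*)$. So $a\in U$ if and only if $a\in U^*$. Thus $U$ is genuine, which means that $S=A_{>0}$.
\end{proof}

The converse takes up the rest of the section. Assume that $G$ is of type $FP_2$ and that finitely many orbits generate $A_{>0}$. We return to the action on $\rr$. By Theorem \ref{fpn}, $\Gamma$ is of type $FP_2$. Metabelian groups of type $FP_2$ are finitely presented \cite{bs80}, so $\Gamma$ is finitely presented.

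Let $\pi\colon\tg\to G$ be an epimorphism with $\tg$ finitely presented. The phrase \emph{we may assume} will mean that a statement holds after imposing on $\tg$ finitely many further relations which are true in $G$. We do this finitely many times, with the aim of making $\ker\pi$ abelian. The method is to make $\widehat G$ act on the preimage of $B$.

Fix a lift of $T$, and denote conjugation by it also by $T$. Let $\Sigma$ be a finite set lifting generators of $G([0,2c])$, and put $\tb=\langle T^k\Sigma:k\in\zz\rangle$. Then $\pi\tb=B$. We may assume that $\tb$ contains $s\Sigma s^{-1}$ and $[s,s']$ for all $s,s'$ in a finite symmetric generating set of $\tg$ which includes the lift of $T$. Then $\tb$ is normal, with finitely generated abelian quotient. So we may assume that $\ker\pi\le\tb$.

Let $Z$ now be a transversal for $A/A_0$ containing $0$. For $z\in Z$, let $\Sigma_z^-,\Sigma_z^+\subset\tb$ be finite sets lifting generators of $G([z-2c,z])$ and $G([z,z+2c])$. Put
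$$L_{z+jc}=\langle T^k\Sigma_z^-:k\le j\rangle,\qquad R_{z+jc}=\langle T^k\Sigma_z^+:k\ge j\rangle.$$
These map onto the subgroups of $B$ supported to the left and to the right of $z+jc$.

We may assume that $L_z$ commutes with $R_z$. Indeed, lift $G_{\le z}$ and $G_{\ge z}$ to finitely generated subgroups $L$ and $R$ of $\tg$. Finitely many relations ensure that
$$[L,R]=1,\quad\Sigma_z^-\subset L,\quad\Sigma_z^+\subset R,\quad T^{-1}L\le L,\quad TR\le R.$$
We may also assume that $\Sigma\subset L_{z+kc}\cap R_{z-kc}$ for some $k$. Then any given element of $\tb$ lies in $L_{z+kc}\cap R_{z-kc}$ for all large $k$, and so it commutes with $L_{z-kc}$ and $R_{z+kc}$.

Call an automorphism of $\tb$ \emph{locally inner} if it agrees with an inner one on each finite set. Let $\cl_a$ and $\cR_a$ be the groups of those for which the conjugating elements can be taken in $L_a$ and in $R_a$, respectively. These two groups commute, so $\mathcal K_z=\operatorname{Inn}(\tb)\cl_z\cR_z$ is a group.

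All our automorphisms will be products of locally inner ones and powers of $T$, so they survive when relations are imposed. Each such $\alpha$ \emph{covers} a homeomorphism $f$ of $\rr$, in the sense that $\pi(\alpha x)=f\pi(x)f^{-1}$. If $\alpha$ is locally inner, $f$ is the limit of the images of the conjugating elements, which stabilise on every interval.

\begin{lem}\label{rigid}
Let $\alpha$ and $\alpha'$ cover the same homeomorphism. Suppose that $\alpha T\alpha^{-1}=\alpha'T\alpha'^{-1}$, or that $\alpha$ and $\alpha'$ agree on $L_{z-kc}$ and $R_{z+kc}$ for some $z$ and $k$. Then we may assume that $\alpha=\alpha'$.
\end{lem}

\begin{proof}
We may assume that they agree on any given finite set. In the first case agreement on $\Sigma$ is enough. In the second case they already agree on all but finitely many of the sets $T^j\Sigma$.
\end{proof}

\begin{lem}\label{transl}
Let $D\le A_0$ be a finitely generated subgroup containing $c$. We may assume that there is a homomorphism $s\mapsto\tT_s$ from $D$ to $\bigcap_z\mathcal K_z$ such that $\tT_s$ covers $T_s$ and $\tT_c=T$.
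\end{lem}

\begin{proof}
Let $h\in\tb$ be such that $\pi h$ is supported in an interval of length $c$. It commutes with all but finitely many $T^kh$, so we may assume that all the $T^kh$ commute. The product of the conjugations by all of them is then an automorphism $h^\infty$. It commutes with $T$ and lies in each $\mathcal K_z$.

Let $s\in A_0\cap(0,c)$ and $a\in A\cap(0,c-s)$. Choose $h_1$ so that $\pi h_1\in G([0,c])$ takes $a$ to $a+s$. Then $T_s$ differs from the map covered by $h_1^\infty$ by a map which commutes with $T_c$ and fixes $a$. So $T_s$ is covered by some $h_1^\infty h_2^\infty$. Such $s$ generate $A_0$. Hence we can lift a basis of $D$ to products of automorphisms $h^\infty$. By Lemma \ref{rigid}, we may assume that the lifts commute and that $\tT_c=T$.
\end{proof}

\begin{lem}\label{homoth}
Let $z\in Z$, and let $p\in P$ satisfy $p>1$ and $pc\in D$. We may assume that there is $\alpha_{z,p}\in\cl_z\cR_z$ which covers $p_z$ and conjugates $T$ to $\tT_{pc}$.
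\end{lem}

\begin{proof}
We may assume that $\tT_{pc}R_z\le R_{z+c}$ and $\tT_{pc}^{-1}L_z\le L_{z-c}$, because $\tT_{pc}$ commutes with $T$ and so only $\Sigma_z^\pm$ need to be checked. Let $g$ be conjugation by an element of $L_z$ whose image agrees with $p_z$ on $[z-c,z]$, and put $\beta=g^{-1}\tT_{pc}g$. For large $k$ we have
\begin{equation}\label{escape}
\beta^kR_z\le R_{z+kc},\qquad\beta^{-k}L_z\le L_{z-kc}.
\end{equation}
The automorphism $\beta T^{-1}$ lies in $\mathcal K_z$ and covers a map fixing $z$. Its inner factor therefore covers an element of $B$ fixing $z$, and we may assume that this factor is given by an element of $L_zR_z$. So $\beta=h_-h_+T$ with $h_-\in\cl_z$ and $h_+\in\cR_z$.

Put $\phi_k=(h_+T)^kT^{-k}\in\cR_z$. Then
$$\phi_{k+1}=\phi_k\cdot T^kh_+T^{-k}=(h_+T)^kh_+(h_+T)^{-k}\cdot\phi_k.$$
The automorphism $h_+T$ maps $R_z$ into itself and agrees there with $\beta$. By \eqref{escape}, both correcting factors lie in $\cR_{z+kc}$ for large $k$, so they eventually fix any given element. Hence $\phi_k$ and $\phi_k^{-1}$ stabilise pointwise. The limit $\phi_+\in\cR_z$ conjugates $T$ to $h_+T$. In the same way, $(h_-T)^{-k}T^k$ converges to some $\phi_-\in\cl_{z-c}$ which conjugates $T$ to $h_-T$.

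Thus $\phi_-\phi_+$ conjugates $T$ to $\beta$, and $\alpha_{z,p}=g\phi_-\phi_+$ conjugates $T$ to $\tT_{pc}$. The map it covers agrees with $p_z$ on $[z-c,z]$ and conjugates $T_c$ to $T_{pc}$, so it is $p_z$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{fp}]
Let $P_0$ be a basis of $P$ consisting of numbers greater than $1$. Fix a finite set of module generators of $A_0$ containing $c$. Let $D_k$ be the subgroup spanned by their images under the ball of radius $k$ in $P$. Consider the group generated by $D_k$ and commuting elements $p\in P_0$, subject to the relations of $D_k$ and to $pT_sp^{-1}=T_{ps}$ for $s\in D_k\cap p^{-1}D_k$. As $k$ grows, these groups form a sequence of epimorphisms between finitely generated groups, with limit $\Gamma$. As $\Gamma$ is finitely presented, one of them, with $k\ge2$, equals $\Gamma$. Apply Lemmas \ref{transl} and \ref{homoth} with $D=D_k$, for all $z\in Z$ and $p\in P_0$.

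Both $\alpha_{0,p}\tT_s$ and $\tT_{ps}\alpha_{0,p}$ conjugate $T$ to $\tT_{pc}$. By Lemma \ref{rigid}, we may assume that they are equal for $s$ in a basis of $D\cap p^{-1}D$. Then $\alpha_{0,p}\alpha_{0,q}$ and $\alpha_{0,q}\alpha_{0,p}$ both conjugate $T$ to $\tT_{pqc}$, and we may assume that they too are equal. We obtain an action $\gamma\mapsto\tilde\gamma$ of $\Gamma$ on $\tb$. By Lemma \ref{rigid} again, we may assume that $\tilde p_z=\alpha_{z,p}$ for all $z\in Z$ and $p\in P_0$.

In particular $\Gamma_z$ preserves $R_z$. So we can define $R_{\gamma z}=\tilde\gamma R_z$, and with it $\cR_{\gamma z}$, for every point $\gamma z\in A$. This agrees with the earlier notation. We claim that we may assume
\begin{equation}\label{mono}
R_{a'}\le R_a\quad\text{for all }a<a'.
\end{equation}
For a single pair this takes finitely many relations. Indeed, translations commute with $T$, so $R_{a'}$ is generated by the images of a finite set under nonnegative powers of $T$, and $TR_a\le R_a$. The inclusion then holds on the whole $\Gamma$-orbit of the pair. The pairs with $a'-a$ in one of finitely many $P$-orbits form finitely many $\Gamma$-orbits. Choosing $P$-orbits which generate $A_{>0}$, we get \eqref{mono} by transitivity.

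For $z\in Z$ and $p\in P_0$, let $\tilde\delta(z,p)$ be the factor of $\alpha_{z,p}$ in $\cR_z$. For fixed $z$, the commutator of two of these is trivial on $L_z$ and on $R_z$. By Lemma \ref{rigid}, we may assume that they commute. So $\tilde\delta(z,\cdot)$ extends to a homomorphism $P\to\cR_z$ whose image commutes with the action of $\Gamma_z$, and $\tilde p_z^{-1}\tilde\delta(z,p)\in\cl_z$ for all $p$. Put
$$\tilde\delta(\gamma z,p)=\tilde\gamma\,\tilde\delta(z,p)\,\tilde\gamma^{-1}\in\cR_{\gamma z}.$$
The first two relations of Lemma \ref{bsq} hold by construction. For the third it is enough to take $a=z\in Z$. By \eqref{mono} we have $\tilde\delta(a',q)\in\cR_z$, so $\tilde\delta(z,p)$ conjugates it in the same way as $\tilde p_z$ does. Hence we have a homomorphism $\rho\colon\widehat G\to\operatorname{Aut}(\tb)$ such that $\rho(f)$ covers $f$.

Let $x\in\Sigma$, and write $\pi x$ as a product of maps $\delta(a,p)$. Each $\tilde\delta(a,p)$ is trivial on $L_{-kc}$ for large $k$, and acts as $\tilde p_a$ on $R_{a'}$ for $a'\ge a$. The product of the corresponding homotheties is the germ of $\pi x$ at $+\infty$, which is trivial. So $\rho(\pi x)$ is trivial on $L_{-kc}$ and $R_{kc}$ for large $k$, and so is conjugation by $x$. By Lemma \ref{rigid}, we may assume that $\rho(\pi x)$ is conjugation by $x$ for $x\in\Sigma$. Since $\rho(T_c)=T$, the same then holds for all $x\in\tb$.

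It follows that $\ker\pi$ is central in $\tb$, and in particular abelian. As $G$ is of type $FP_2$, the abelianisation of $\ker\pi$ is a finitely generated $\zz G$-module. So $\ker\pi$ is the normal closure of a finite set, and $G$ is finitely presented.
\end{proof}

\section{Cyclic slope groups and examples}

\begin{thm}\label{cyclic}
Let $P=\langle\lambda\rangle$ with $\lambda>1$, and let $A$ be finitely generated as a module.
\begin{enumerate}
\item $G$ is finitely generated if and only if $\lambda$ is algebraic and is either an algebraic unit or not conjugate to $\lambda^{-1}$.
\item $G$ is of type $FP_2$ if and only if $\lambda$ is an algebraic integer. It is then of type $FP_\infty$.
\item $G$ is finitely presented if and only if $\lambda$ is a Perron number and $A$ spans a one-dimensional space over $\qq(\lambda)$. It is then of type $F_\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
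Here $A_0=(\lambda-1)A\cong A$, and $\Gamma$ is finitely generated. Put $K=\qq(\lambda)$.

(1) If $\lambda$ is transcendental, then $A\otimes\qq$ is free over $\qq[\lambda^{\pm1}]$, so $A/A_0$ is infinite. Otherwise let $f\in\zz[t]$ be the primitive minimal polynomial of $\lambda$. Then $A/A_0$ is killed by $f(1)\ne0$, so it is finite. By the Wang sequence, $H_2(\Gamma;\zz)\cong(\Lambda^2A)_P$. We must decide when this group is finitely generated.

If $\lambda$ is a unit, then $A$ itself is a finitely generated abelian group. If $f(\lambda^{-1})\ne0$, then the ring $\zz[t^{\pm1}]/(f(t),f(t^{-1}))$ is killed by a nonzero integer, and it is finite because $f$ is primitive. The group $(A\otimes A)_P$ is a finitely generated module over this ring, so $(\Lambda^2A)_P$ is finite.

Suppose finally that $f(\lambda^{-1})=0$, so that $K$ has an involution with $\bar\lambda=\lambda^{-1}$. Take a nonzero module map $\psi\colon A\to K$. The form
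$$(a,a')\mapsto\psi(a)\overline{\psi(a')}-\overline{\psi(a)}\psi(a')$$
is alternating, $P$-invariant and nonzero. So it maps $(\Lambda^2A)_P$ onto a nonzero $\zz[\lambda+\lambda^{-1}]$-submodule of $K$. If this is a finitely generated group, then $\lambda+\lambda^{-1}$ is an algebraic integer, and $\lambda$ is a unit.

(2) Let $\Lambda=\zz[\Gamma_{\le1}]$ and $h(x)=x/\lambda$. If $G$ is of type $FP_2$, then by Theorem \ref{fpn} the augmentation ideal of $\Lambda$ is generated as a left ideal by $h-1$ and finitely many $T_{a_i}-1$. Apply the linear extension of $\gamma\mapsto\gamma(0)$. It shows that the $a_i$ generate $A_0$ over $\zz[\lambda^{-1}]$. So $\lambda$ is integral over $\zz[\lambda^{-1}]$, and hence over $\zz$.

Conversely, let $\lambda$ be an algebraic integer. Then $A_0=\bigcup_k\lambda^{-k}L$ for a finitely generated group $L$ with $\lambda L\subset L$. So $\Gamma$ is an ascending HNN extension of $L$, and it is of type $FP_\infty$. Join each coset $\gamma L$ in $\Gamma_{\le1}/L$ to $\gamma hL$. The resulting graph is a tree, since each vertex has one outgoing edge, which lowers the slope, and any two forward rays meet. Its chain complex is an exact sequence
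$$0\to\Lambda\otimes_L\zz\to\Lambda\otimes_L\zz\to\zz\to0.$$
As $\Lambda$ is free over $\zz L$, the monoid $\Gamma_{\le1}$ is of type $FP_\infty$. So Theorem \ref{fpn} applies for all $n$.

(3) By (2) and Theorem \ref{fp}, we can take $\lambda$ to be an algebraic integer, and we must decide when finitely many orbits $Ps$ generate $A_{>0}$.

Suppose that they do. Let $\varphi\colon A\to\mathbb C$ be additive, with $\varphi(\lambda a)=\nu\varphi(a)$ for some $\nu$ with $|\nu|\ge\lambda$. The generators $\lambda^ks$ which are at most $1$ have $k$ bounded above, so they satisfy $|\varphi(\lambda^ks)|\le C\lambda^ks$ for a constant $C$. Hence $|\varphi(a)|\le Ca$ for all $a\in A\cap(0,1]$. So $\varphi$ extends to a continuous additive map on $\rr$, and it is a multiple of the inclusion. Applied to $K$-linear functionals on $KA$, this shows that $KA$ has dimension one. Applied to their composites with the embeddings $K\to\mathbb C$, it shows that $\lambda$ is a Perron number.

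The converse is the cone argument familiar from Lind's work \cite{lind}. Write $A=\bigcup_k\lambda^{-k}L$ with $L$ finitely generated and $\lambda L\subset L$. The inclusion $L\subset\rr$ extends to a linear functional $\iota$ on $L\otimes\rr$. By hypothesis, $\lambda$ is a simple and strictly dominant eigenvalue of multiplication by $\lambda$ on this space. Let $v$ be its eigenvector with $\iota(v)=1$. Choose a rational polyhedral cone having $v$ in its interior, on which $\iota$ is positive except at $0$. By Gordan's lemma, the points of $L$ in this cone form a finitely generated monoid. For any $a\in A_{>0}$, the vector $\lambda^ka$ lies in $L$ for large $k$, and its direction tends to that of $v$. So it eventually lies in the monoid, and the orbits of the generators of the monoid generate $A_{>0}$.
\end{proof}

The failure of finite generation in (1) can be seen directly, through an analogue of the Sah--Arnoux--Fathi invariant. If $g\in G$ maps consecutive pieces of lengths $l_i$ affinely to pieces of lengths $m_i$, put
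$$\omega(g)=\sum_{i<j}(m_i\wedge m_j-l_i\wedge l_j)\in(\Lambda^2A)_P.$$
This is unchanged by subdivision, so $\omega$ is a homomorphism. Let $u,u'\in A_{>0}$ be small and congruent modulo $A_0$. Placing a PL homeomorphism $[0,u]\to[0,u']$ next to a translate of its inverse gives an element with $\omega=2u'\wedge u$. For $\lambda=(7+\sqrt{33})/4$ and $A=\zz[\lambda^{\pm1}]$ we have $(\Lambda^2A)_P\cong\zz[1/2]$, and so $F(\lambda)$ maps onto a subgroup of finite index in $\zz[1/2]$.

\begin{cor}
There are uncountably many pairwise nonisomorphic groups of type $FP_\infty$ which contain no nonabelian free subgroup.
\end{cor}

\begin{proof}
For irrational $\alpha\in(0,1)$, let $A=\zz[1/2]+\alpha\zz[1/2]$ and $H_\alpha=G([0,1];A,\langle2\rangle)$. This group is of type $FP_\infty$ by Theorem \ref{cyclic}. Like every group of piecewise linear homeomorphisms of an interval, it has no nonabelian free subgroup \cite{brinsquier}.

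Given $f,g\in H_\alpha$ and $x_0\in A\cap(0,1)$, put $x_{k+1}=f(x_k)$ if $f(x_k)<g(x_0)$, and $x_{k+1}=g^{-1}f(x_k)$ otherwise. Record the upper density of the set of $k$ for which the second case occurs. As $f$, $g$ and $x_0$ vary, we get a countable set of real numbers. It contains $\alpha$: take $x_0=1/4$, and let $f$ and $g$ translate $[1/4,1/2]$ by $\alpha/8$ and $1/8$.

By \cite[Theorem E16.4]{bs}, an isomorphism between two of these groups is induced by a homeomorphism of $(0,1)$ matching their sets of breakpoints. Composing with $x\mapsto1-x$ if necessary, we can take it to be increasing. So our countable set is an isomorphism invariant, and each isomorphism class contains only countably many $H_\alpha$.
\end{proof}

Finally, every finiteness length occurs once $P$ is allowed to have higher rank.

\begin{cor}
Let $n\ge1$, let $q_0,\dots,q_n$ be distinct primes, and put $A=\zz[1/(q_0\cdots q_n)]$ and $P=\{\prod q_i^{e_i}:\sum e_i=0\}$. Then $G$ is of type $FP_n$ but not of type $FP_{n+1}$.
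\end{cor}

\begin{proof}
Here $A=\zz[P]$, and $A_0$ is a nonzero ideal, so it has finite index. The homology of $\Gamma$ is finitely generated in each degree, because $A_0$ is locally cyclic and is a finitely generated module.

For a finitely generated metabelian group of finite rank, let $\Sigma^c$ be the set of nonzero characters outside $\Sigma^1$. By \cite{aberg}, the group is of type $FP_m$ if and only if no nonempty sum of at most $m$ elements of $\Sigma^c$ vanishes. In that case, by \cite{meinert}, these sums are exactly the characters outside the homological invariant $\Sigma^m$.

For our $\Gamma$, up to a common sign, $\Sigma^c$ consists of the positive multiples of the $q_i$-adic valuations $e_i$. The only linear relation among these is $\sum e_i=0$. So $\Gamma$ is of type $FP_n$ but not $FP_{n+1}$. The logarithm of the slope is $\sum e_i\log q_i$. Since the $\log q_i$ are distinct, it is not a linear combination of $n-1$ of the $e_i$. Now apply Theorem \ref{fpn}.
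\end{proof}

\section{Conclusions and future directions}

Theorems \ref{fpn} and \ref{fp} reduce the properties $F_n$ and $FP_n$ of every Bieri--Strebel group on a compact interval to properties of the ordered module $A$ and the metabelian group $\Gamma$. When $A$ has finite rank, conditions (2) and (4) of Theorem \ref{fpn} can be read off from valuations, as in the last proof. For modules of infinite rank they remain questions about metabelian groups, which we have not tried to decide.

Our argument shows that finite presentations exist, but it does not produce short ones, nor normal forms and metric estimates like those of \cite{bnr}.

\begin{question}
For a Perron number $\lambda$, can a presentation of $F(\lambda)$ be read off from a primitive integer matrix with spectral radius $\lambda$? What is the Dehn function of $F(\lambda)$?
\end{question}

The categories used here make sense on the circle and on the Cantor set as well.

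\begin{question}
Do Theorems \ref{fpn} and \ref{fp} hold for the analogues of Thompson's groups $T$ and $V$ with slopes in $P$ and breakpoints in $A$?
\end{question}

\begin{thebibliography}{99}

\bibitem{aberg} H.~\AA berg. Bieri--Strebel valuations (of finite rank). {\em Proc. London Math. Soc. (3)}, 52:269--304, 1986.

\bibitem{bb} M.~Bestvina and N.~Brady. Morse theory and finiteness properties of groups. {\em Invent. Math.}, 129:445--470, 1997.

\bibitem{be} R.~Bieri and B.~Eckmann. Finiteness properties of duality groups. {\em Comment. Math. Helv.}, 49:74--83, 1974.

\bibitem{br} R.~Bieri and B.~Renz. Valuations on free resolutions and higher geometric invariants of groups. {\em Comment. Math. Helv.}, 63:464--497, 1988.

\bibitem{bs80} R.~Bieri and R.~Strebel. Valuations and finitely presented metabelian groups. {\em Proc. London Math. Soc. (3)}, 41:439--464, 1980.

\bibitem{bs} R.~Bieri and R.~Strebel. {\em On groups of PL-homeomorphisms of the real line}. Mathematical Surveys and Monographs 215, Amer. Math. Soc., 2016. arXiv:1411.2868.

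\bibitem{brinsquier} M.~G. Brin and C.~C. Squier. Groups of piecewise linear homeomorphisms of the real line. {\em Invent. Math.}, 79:485--498, 1985.

\bibitem{brown} K.~S. Brown. Finiteness properties of groups. {\em J. Pure Appl. Algebra}, 44:45--75, 1987.

\bibitem{brownleary} T.~M. Brown and I.~J. Leary. Groups of type $FP$ via graphical small cancellation. {\em Groups Geom. Dyn.}, 19:1--35, 2025.

\bibitem{bf} J.~Burillo and M.~Felipe. Finite generation for the group $F(\frac32)$. arXiv:2409.09195.

\bibitem{bnr} J.~Burillo, B.~Nucinkis, and L.~Reeves. An irrational-slope Thompson's group. arXiv:1806.00108.

\bibitem{cleary95} S.~Cleary. Groups of piecewise-linear homeomorphisms with irrational slopes. {\em Rocky Mountain J. Math.}, 25:935--955, 1995.

\bibitem{cleary00} S.~Cleary. Regular subdivision in $\zz[\frac{1+\sqrt5}{2}]$. {\em Illinois J. Math.}, 44:453--464, 2000.

\bibitem{greenberg} P.~Greenberg. Classifying spaces for foliations with isolated singularities. {\em Trans. Amer. Math. Soc.}, 304:417--429, 1987.

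\bibitem{higman} G.~Higman. On infinite simple permutation groups. {\em Publ. Math. Debrecen}, 3:221--226, 1954.

\bibitem{hsz} J.~Hyde, R.~Skipper, and M.~C.~B. Zaremsky. Action graphs, semiconjugacy, and non-embedding in Thompson's group $V$. arXiv:2605.20564.

\bibitem{leary} I.~J. Leary. Uncountably many groups of type $FP$. {\em Proc. London Math. Soc. (3)}, 117:246--276, 2018.

\bibitem{lind} D.~A. Lind. The entropies of topological Markov shifts and a related class of algebraic integers. {\em Ergodic Theory Dynam. Systems}, 4:283--300, 1984.

\bibitem{mpn} C.~Mart\'inez-P\'erez and B.~Nucinkis. Bredon cohomological finiteness conditions for generalisations of Thompson groups. {\em Groups Geom. Dyn.}, 7:931--959, 2013.

\bibitem{meinert} H.~Meinert. The homological invariants for metabelian groups of finite Pr\"ufer rank: a proof of the $\Sigma^m$-conjecture. {\em Proc. London Math. Soc. (3)}, 72:385--424, 1996.

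\bibitem{molyneux} L.~Molyneux. Tree pairs for algebraic Bieri--Strebel groups. arXiv:2602.08748.

\bibitem{stein} M.~Stein. Groups of piecewise linear homeomorphisms. {\em Trans. Amer. Math. Soc.}, 332:477--514, 1992.

\bibitem{tanner} O.~Tanner. Studying Stein's groups as topological full groups. arXiv:2312.07375.

\bibitem{winstone} N.~Winstone. PhD thesis, Royal Holloway, University of London. The results are summarised in \cite{molyneux}.

\end{thebibliography}

\end{document}
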